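\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\begin{document}
\title{Einstein Metrics and Homological Rigidity\\ in Dimension Five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct closed Einstein 5-manifolds, not locally symmetric, which
have the same fundamental group and cohomology ring as the product of a
hyperbolic 3-manifold with a surface. The surface may be a torus; when
it is hyperbolic, the volume may exceed that of the product by an
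arbitrarily large factor. The examples are singular surface fibrations
whose fibers follow a Weil-Petersson geodesic between two nodal curves.
\end{abstract}

In dimension 4, a little topological information can determine an
Einstein metric completely. Berger \cite{bes} observed that a closed
Einstein 4-manifold of Euler characteristic zero is flat, and
LeBrun \cite{leb} used the Seiberg-Witten equations to show that a
compact complex-hyperbolic surface has only one Einstein metric, up to
scale and diffeomorphism. In the real-hyperbolic case, the proof of the
corresponding result \cite{bcg} needs nothing beyond homology:

\begin{thm}[Besson-Courtois-Gallot]\label{old}
Let $X$ be a closed oriented hyperbolic 4-manifold, and let $M$ be a
closed Einstein 4-manifold. Any map $M\to X$ which induces an
isomorphism on integral homology is homotopic to a homothety.
\end{thm}

In each of these arguments, the Gauss-Bonnet formula bounds the volume
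of an Einstein metric from above in terms of the Betti numbers. LeBrun
\cite{leb} asks whether uniqueness persists for irreducible symmetric
spaces of higher dimension, and it is natural to look first for a
substitute for this bound. We will show that in dimension 5 there is no
substitute which singles out the locally symmetric volume, even if the
fundamental group is prescribed along with the cohomology ring. Every
negative Einstein metric below, including the hyperbolic ones, is scaled
so that $\Ric=-g$.

\begin{thm}\label{main}
Let $\Sigma$ be a closed oriented surface of positive genus, and let
$k\ge2$. There are closed hyperbolic 3-manifolds $Y_n$, closed
5-manifolds $M_n$ with Einstein metrics which are not locally symmetric,
and degree-one maps
$$f:M_n\to Y_n\times\Sigma$$
which induce isomorphisms on the fundamental group and on integral
homology. As $n\to\infty$, we have $\vol Y_n\to\infty$ and
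$$\frac{\vol M_n}{\vol Y_n}\longrightarrow 2\pi\,(|\chi(\Sigma)|+2k).$$
\end{thm}

For the locally symmetric metric on $Y_n\times\Sigma$, this ratio is
$2\pi|\chi(\Sigma)|$. When $\Sigma=T^2$, we obtain negative Einstein
manifolds with the fundamental group and cohomology of an aspherical
manifold on which a torus acts freely; Berger's theorem forbids this in
dimension 4. Theorem \ref{main} does not, however, settle LeBrun's
question. The symmetric space which occurs here is reducible, and we do
not claim that $f$ is a homotopy equivalence.

The closest earlier work is the gluing of negative Einstein metrics by
Anderson \cite{and}, Bamler \cite{bam} and Fine-Premoselli \cite{fp}. We
use their gauge, which is due to Biquard \cite{biq}, and we combine
H\"older and $L^2$ norms as Hamenst\"adt and J\"ackel do \cite{hj}.
Slowly varying hyperbolic fibers appear in the work of Fine \cite{fine},
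and Taub-NUT bubbles in collapsing circle bundles in that of Foscolo
\cite{fos} and Hein-Sun-Viaclovsky-Zhang \cite{hsvz}. Our construction
plays these two mechanisms against each other. We add $k$ handles to
$\Sigma$, and then kill their meridians at one end of a long 3-manifold,
and their longitudes at the other, by Taub-NUT bubbles. The bubbles
pinch the curves which they kill, and the tension in the Weil-Petersson
geodesic joining the two ends holds these curves open.

Throughout, $n$ is a large integer, and
$$\delta=\tfrac1{100},\qquad \tau=n^{-2},\qquad \eps=n^{-2-\delta}.$$
The symbols $\lesssim$, $\asymp$, $O$ and $o$ refer to $n\to\infty$, and
are uniform in the gluing parameters introduced below.

\section{Long Heegaard Splittings}

Let $R$ be a pair of pants. The boundary $S$ of the handlebody
$R\times[-1,1]$ has the pants decomposition $\partial R\times\{0\}$. Fix
a path in the pants graph from this decomposition to its image under a
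diffeomorphism, such that no curve belongs to every vertex of the path,
and concatenate $J$ successive translates of it. Cap off both ends of
$S\times I$ with copies of the handlebody, matching the first and last
decompositions, and drill out the curves of the path at their respective
levels. By Agol \cite[\S2]{agol}, each elementary move contributes one
or two regular ideal octahedra, glued to the rest along totally geodesic
pairs of pants; each handlebody simply identifies two such pants. We
obtain a cusped hyperbolic manifold which is a chain of $J$ blocks of
finitely many types, and each cusp meets boundedly many blocks.

Perform $1/n$ surgery, relative to the surface framing, on the six curves
of the first and last decompositions, and $1/q$ surgery on all the
others. The filling theorem \cite[Theorem 4]{hj} says that if at most
$Ce^{r/2}$ cusps come within distance $r$ of any point, then every
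filling along sufficiently long slopes is hyperbolic, with metric as
close as we please to the original one outside the new Margulis tubes;
the required length depends only on $C$ and the desired accuracy. We may
therefore fix $q$, independent of $J$ and $n$, so that the result $Y$ is
hyperbolic. Apart from the six tubes at its ends, $Y$ is a chain of
blocks of bounded diameter and bounded geometry.

These surgeries amount to Dehn twists. Thus $Y$ is the union of a
product $S\times I$ and two handlebodies $H_\pm$, where $H_\pm$ is a
regular neighborhood of a pair of pants $R_\pm$ bounded by the cores of
three of the end tubes. We take $H_\pm$ to contain these tubes, and to
meet boundedly many blocks.

The boundary of an end tube is a flat torus of area $\asymp1$, with a
meridian of length $\asymp n$ and a longitude, parallel to $R_\pm$, of
length $\asymp1$. Its core therefore has length $\asymp\tau$ and
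rotation angle $\asymp1/n$. In cylindrical coordinates, with angle
$\vartheta$ and height $s$, the longitudes are thus the orbits of a
\emph{screw field}
$$\partial_s+P\partial_\vartheta,\qquad |P|\asymp n.$$
Choose a closed 1-form $\omega$ on $Y-\partial R_\pm$ which is
Poincar\'e dual to $R_\pm$, is supported in $H_\pm$, equals
$\pm(d\vartheta-P\,ds)/2\pi$ in the end tubes, and is bounded with all
its derivatives elsewhere. On the tori at distance $\ge\frac12$ from a
core, the product of $|\omega|^2$ and the area is bounded. Hence the
integral of $|\omega|^2$ outside the $\frac12$-neighborhood of the cores
is $O(\log n)$.

\begin{lem}\label{height}
There are an integer $L\asymp J$ and a function $u$ on $Y$, with bounded
derivatives and bounded oscillation on each block, such that $u<-2$ near
$H_-$ and $u>L+2$ near $H_+$. On $\{-2\le u\le L+2\}$ the function is
harmonic, and
$$\int_Y\phi(u)|du|^2=\int\phi(t)\,dt$$
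for every $\phi$ supported in $[-2,L+2]$. Each of the sets
$\{|u-t|\le1\}$, $\{u\le0\}$ and $\{u\ge L\}$ lies in a bounded number
of consecutive blocks.
\end{lem}
\begin{proof}
Let $u$ be the potential of a unit sink and a unit source, each spread
over a ball in the thick part of an end block. Its flux through any level
set is at most 1, and is exactly 1 when the level set separates the two
balls. Thus $\int_{a\le u\le b}|du|^2\le b-a$. If $D$ is the largest
oscillation of $u$ on a block, elliptic estimates and the maximum
principle in the tubes give $D\lesssim1+\sqrt D$, so that $D\lesssim1$.

A unit flux crosses each intermediate block, so the energy near that
block is $\gtrsim1$. If the values of $u$ on two blocks differ by $d$,
the maximum principle shows that the energy between them is at most
$d+O(1)$. The distance between the blocks is therefore comparable to
$d$, up to an additive constant. Now add a suitable constant to $u$.
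\end{proof}

We choose $J$, and define $K$, so that
\begin{equation}\label{scales}
L^{-1}\asymp\eps^{3/2}\tau,\qquad K=L\eps^{1/2}\asymp(\eps\tau)^{-1}.
\end{equation}
Our fiber $F$ will be the surface obtained from $\Sigma$ by adding $k$
handles, equipped with a hyperelliptic involution $\iota$.

\begin{lem}\label{curves}
There are two systems $\alpha$ and $\beta$, each consisting of $k$
disjoint curves on $F$, such that
\begin{itemize}
\item $\iota$ preserves each curve and reverses its orientation;
\item every essential simple closed curve crosses $\alpha$ or $\beta$;
\item attaching 2-handles to $F\times[0,1]$ along $\alpha\times\{0\}$
and $\beta\times\{1\}$ produces $\Sigma\times I$.
\end{itemize}
\end{lem}
\begin{proof}
Lift $2k$ consecutive arcs between branch points to a chain
$\alpha_1,\beta_1,\dots,\alpha_k,\beta_k$. This has the first and third
properties. Now push a small disk about the arc beneath $\alpha_1$
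around a filling loop in the complement of the other branch points. By
Kra's theorem \cite{kra}, the square $\varphi$ of a lift of this map is
pseudo-Anosov on $F-\alpha_1$. It becomes isotopic to the identity when
$\alpha_1$ is compressed, so we may replace $\alpha$ by
$\varphi^j(\alpha)$ without losing either property. For large $j$, the
curves $\varphi^j(\alpha_2)$ and $\beta_2$ fill $F-\alpha_1$, while
$\alpha_1$ itself crosses $\beta_1$.
\end{proof}

For $c\in\alpha$, the product of $H_-$ with an annulus about $c$ is a
subset $S^1\times B$ of $Y\times F$, where
$B=H_-\times[-1,1]\cong R\times D^2$. The circle acts on
$$\partial B=(R\times S^1)\cup(\partial R\times D^2)$$
by rotating the second factor. Remove $S^1\times B$, and glue in
$D^2\times\partial B$ by the map
\begin{equation}\label{twist}
(\theta,x)\mapsto(\theta,\theta\cdot x).
\end{equation}
Do the same with $H_+$ for each $c\in\beta$, and call the result $M$.
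Rotation of the annulus extends over $D^2\times\partial B$ as the
diagonal circle action, whose orbit space is the mapping cylinder of
$\partial B\to R$, namely $B$. In other words, we have replaced the
trivial circle bundle over $B$ by the bundle over
$B-(\partial R_\pm\times\{0\})$ whose relative Chern class is dual to
$R_\pm\times\{0\}$, completed by circles of fixed points.

\begin{prop}\label{top}
There is a degree-one map $f:M\to Y\times\Sigma$ which induces
isomorphisms on $\pi_1$ and on integral homology.
\end{prop}
\begin{proof}
Let $M_0$ be obtained by using the identity in place of (\ref{twist}).
It consists of $H_-$ times the surface compressed along $\alpha$, $H_+$
times the surface compressed along $\beta$, and $S$ times the 3-manifold
of Lemma \ref{curves}. Thus $M_0=Y\times\Sigma$.

The map (\ref{twist}) acts trivially on $\pi_1$, since the circle action
has fixed points. It also acts trivially on homology. Indeed, as $R$ is
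planar, $H_1(\partial B)$ is generated by the fixed circles, while
$H_2(\partial B)$ is generated by invariant spheres; so every cycle swept
out by the action is null-homologous.

By van Kampen's theorem and the asphericity of $M_0$, the identity map
of the common part of $M$ and $M_0$ extends to a map $f$ which is an
isomorphism on $\pi_1$. The class $f_*[M]-[M_0]$ is represented by
twisted doubles of $D^2\times\partial B$. These have free fundamental
group, so the class vanishes. Hence $f$ has degree one, and $f_*$ is
split surjective. Since the Mayer-Vietoris sequences give $M$ and $M_0$
the same Betti numbers over every field, $f_*$ is an isomorphism.
\end{proof}

\section{Weil-Petersson Geodesics}

We represent tangent vectors to the Teichm\"uller space of $F$ by
transverse traceless (TT) tensors, with the $L^2$ norm. The following
facts are due to Wolpert and others; see \cite{w1,w2}, and
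\cite[\S3]{w3} for the formulas.

The sectional curvature is negative, and the completion is a CAT(0)
space, stratified by the sets of pinched curves. The closure of each
stratum is convex. In the interior of a geodesic, exactly those curves
are pinched which are pinched at both ends. If $\ell_c$ is the length of
$c$, then $\zeta_c=\ell_c^{1/2}$ has positive definite Hessian. The
tangent cone at a point of a stratum is the product of the tangent space
of the stratum and an orthant with coordinates $\zeta_c$, and a geodesic
leaving for the interior has all these coordinates positive. Finally,
for disjoint or equal simple curves of bounded length, the gradients
$\xi_c=\nabla\zeta_c$ satisfy
\begin{gather}
\langle\xi_c,\xi_{c'}\rangle=c_1\delta_{cc'}+O(\zeta_c^3\zeta_{c'}^3),
\qquad\langle\xi_c,i\xi_{c'}\rangle=0,\label{pair}\\
D_X\xi_c=c_2\,\zeta_c^{-1}\langle i\xi_c,X\rangle\,i\xi_c
+O(\zeta_c^3|X|),\label{conn}
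\end{gather}
where $c_1$ and $c_2$ are positive constants.

Let $\T$ be the totally geodesic submanifold fixed by $\iota$, and let
$\cS_-$ and $\cS_+$ be the closed strata where $\alpha$ and $\beta$,
respectively, are pinched.

\begin{lem}\label{perp}
There is a unique shortest geodesic $\Phi_*$, defined on $[0,1]$, from
$\cS_-$ to $\cS_+$. Its interior lies in $\T$, and only $\alpha$ or
$\beta$ is pinched at its ends. If the ends of a sequence of geodesics
approach $\cS_\pm$, and their lengths approach the length $D_*$ of
$\Phi_*$, then they converge uniformly to $\Phi_*$.
\end{lem}
\begin{proof}
Two points of $\cS_\pm$ at bounded distance determine pants
decompositions containing $\alpha$ and $\beta$ which are at bounded
distance in the pants graph \cite{brock}. Every essential subsurface
meets $\alpha$ or $\beta$, which determines the projection of one of the
two decompositions to that subsurface up to bounded error. By the
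distance formula of Masur and Minsky \cite{mm}, the two points therefore
lie in a bounded set. The convex function $d(\cdot,\cS_+)$ on $\cS_-$
thus has bounded sublevel sets, and attains its minimum. No curve can be
pinched at both ends of the resulting geodesic $\Phi_*$. If an additional
curve were pinched at one end, opening it would shorten $\Phi_*$, by the
description of the tangent cone.

Suppose that a sequence as in the statement does not converge to
$\Phi_*$. Moving its endpoints toward those of $\Phi_*$, we may assume
that its uniform distance from $\Phi_*$ is a small positive constant.
Projection to $\cS_\pm$ does not increase distance, and takes each of
these geodesics to within $o(1)$ of its endpoint. The distance from
$\Phi_*(t)$, which is convex in $t$, is therefore asymptotically
constant. Near $\Phi_*(\frac12)$ we may pass to a limit, and obtain a
flat strip, which is impossible. This also proves uniqueness, and hence
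$\iota$-invariance.
\end{proof}

Fix $\sigma>0$ so small that the $2\sigma$-ball about $\Phi_*(\frac12)$
is relatively compact and, within $2\sigma$ of $\Phi_*([0,\frac12])$,
the curves of $\alpha$ have bounded length while all other simple
geodesics have length bounded below. We require the same of $\beta$ on
the other half.

Let $b\ge0$ be an even bump function of integral 1 supported in
$(-\frac1{10},\frac1{10})$, and put $b_j(t)=b(t-j)$. We consider paths
$\Phi:\R\to\T$ which are constant for $t\le-1$ and for $t\ge L+1$, and
satisfy
$$D_t\dot\Phi=\sum_{j=0}^Lb_ja_j,\qquad a_j\text{ parallel along }\Phi.$$
They are parameterized by $\Phi(L/2)$ and the vectors $a_j$, subject to
$\sum a_j=0$, and so form a manifold of dimension $(L+1)\dim\T$.

\begin{defn}
Such a path is \emph{admissible} if
\begin{enumerate}
\item[(a)] $d(\Phi(t),\Phi_*(t/L))<\sigma$ for $0\le t\le L$;
\item[(b)] $\sum|a_j|<C_0/L$;
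\item[(c)] $C_0^{-1}<L\zeta_c(\Phi(t))/(K+t)<C_0$ for $c\in\alpha$ and
$-1\le t\le L/2$, and likewise for $c\in\beta$ with $\Phi(L-t)$ in place
of $\Phi(t)$.
\end{enumerate}
\end{defn}
Here $C_0$ is a constant which will be fixed in a moment. The admissible
paths form an open set with compact closure.

Let $z_j$ be the convolution of $b$ with the piecewise linear function
which equals 1 at $j$, vanishes at the other integers in $[0,L]$, and is
constant on each side of this interval. Then $\sum z_j=1$, and each
$z_j''$ is a combination of $b_{j-1},b_j,b_{j+1}$. The matrix
$G_{ij}=\int z_ib_j$ is symmetric, tridiagonal and non-negative, with row
sums 1 and diagonal entries at least $\frac45$. Its inverse has row sums
1, and decays exponentially away from the diagonal.

Given numbers $\tau_c\asymp\tau$, put
$$U_-=2\sum_{c\in\alpha}\tau_c\ell_c^2,\qquad
U_+=2\sum_{c\in\beta}\tau_c\ell_c^2,$$
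and let $p=(\nabla U_-(\Phi(-1)),0,\dots,0,\nabla U_+(\Phi(L+1)))$,
regarded as a sequence of parallel fields. The Einstein equation will
eventually reduce to a perturbation of $Ga=p$.

\begin{prop}\label{degree}
If $C_0$ is large enough, then for large $n$ no path on the boundary of
the admissible set satisfies
\begin{equation}\label{almost}
\textstyle\sum_j|(Ga-p)_j|=o(1/L).
\end{equation}
The section $Ga-p$ has odd degree on the admissible set.
\end{prop}
\begin{proof}
Consider paths in the closure of the admissible set which satisfy
(\ref{almost}). Their speed and $|p|$ are $O(1/L)$. Put $t_1=\sqrt K$,
$x=\Phi(t_1)$ and $y=\Phi(L-t_1)$. The total acceleration between $x$ and
$y$ is $o(1/L)$. Outside this interval the path moves by only
$o(\sqrt\eps)$, so that (\ref{conn}) gives
\begin{equation}\label{ends}
\dot\Phi(t_1)=\nabla U_-(x)+o(1/L),\qquad
\dot\Phi(L-t_1)=-\nabla U_+(y)+o(1/L).
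\end{equation}
By convexity of distance, $\Phi$ is within $o(1)$ of the geodesic from
$x$ to $y$, and its speed between these points is $(D+o(1))/L$, where
$D=d(x,y)$.

Let $x_*,y_*$ be the ends of $\Phi_*$. Since $U_-$ is convex and vanishes
at $x_*$, distance from $x_*$ is non-decreasing in the direction of
$\nabla U_-$. The squared distance has Hessian at least 2, so
(\ref{ends}) yields
$$d(y,x_*)^2\ge d(x,x_*)^2+D^2-o(1),\qquad
d(x,y_*)^2\ge d(y,y_*)^2+D^2-o(1).$$
In a CAT(0) space, the sum of the left sides is at most
$d(x,x_*)^2+d(y,y_*)^2+2DD_*$. Hence $D\le D_*+o(1)$, and Lemma
\ref{perp} shows that the distance in (a) tends to zero. Moreover
$|p_0|$ and $|p_L|$ are $(D_*+o(1))/L$, so (b) holds with a constant
independent of $C_0$.

For $c\in\alpha$, let $Z^2=\langle\dot\Phi,\xi_c\rangle^2+
\langle\dot\Phi,i\xi_c\rangle^2$. The singular terms in (\ref{conn})
cancel in its derivative, and we find that
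$$|\dot\zeta_c|\le Z,\qquad
|\dot Z|\lesssim\zeta_c^3L^{-2}+|D_t\dot\Phi|$$
on $[t_1,L/2]$. Since $\zeta_c(x)\to0$, while $\zeta_c(\Phi(L/2))$ has a
positive limit, Gronwall's inequality forces $Z(t_1)\gtrsim1/L$. It now
follows from (\ref{pair}) and (\ref{ends}) that
$$\dot\zeta_c(t_1)\asymp\tau\,\zeta_c(x)^3\asymp1/L,$$
so that $\zeta_c(x)\asymp K/L$. By convexity, $\dot\zeta_c\asymp1/L$ on
all of $[t_1,L/2]$. None of these constants depends on $C_0$, and
$\beta$ is treated in the same way. This proves the first assertion.

The argument is unaffected if we deform $G$ linearly to the identity,
and then shrink $b$ to a point mass. The paths become broken geodesics
with vertices $x_0,\dots,x_L$, and $p-a$ becomes the gradient of
$$\tfrac12\sum d(x_j,x_{j+1})^2+U_-(x_0)+U_+(x_L).$$
This function has positive definite Hessian, so it has at most one
critical point, which is non-degenerate. In the completion, its sublevel
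set at height $D_*^2/2L$ is non-empty and converges to $\Phi_*$, by Lemma
\ref{perp}. It therefore has a minimum, which is a geodesic. No curve is
pinched at an end of this geodesic, since shortening it gains to first
order in the first term and costs only to fourth order in $U_\pm$. The
preceding estimates, with $t_1=0$, now show that it is admissible.
\end{proof}

An admissible path is represented by $\iota$-invariant hyperbolic metrics
$m_t$ for which $\dot m$ is TT. For $-1\le t\le L+1$, put
$$\eta_t=(K+\min(t,L-t))^{-1}.$$
By (c), the systole of $m_t$ is $\gtrsim(L\eta_t)^{-2}\gtrsim\eps$. A TT
tensor of unit $L^2$ norm is therefore $O(L\eta_t)$ pointwise, together
with its derivatives.

On traceless tensors, $\nabla^*\nabla-2=2\operatorname{div}^*
\operatorname{div}$. The non-zero spectrum of this operator is that of
$\nabla^*\nabla+1$ on 1-forms, and so lies in $[1,\infty)$, however short
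the geodesics may be. If $\nu$ is a TT field along the path, the TT part
of $\dot\nu$ is $D_t\nu$, while the trace and divergence of $\dot\nu$ are
bilinear in $\dot m$, $\nu$ and their first derivatives. Elliptic
estimates and induction on the number of $t$-derivatives now give
\begin{equation}\label{slow}
|\dot m|\lesssim\eta_t,\qquad \|\dot m\|_{L^2}\lesssim1/L,\qquad
\|\ddot m-D_t\dot\Phi\|_{L^2}\lesssim\eta_t/L,\qquad
\|\dot\nu\|_{L^2}\lesssim\eta_t
\end{equation}
for parallel unit fields $\nu$. The same bounds hold for any fixed number
of further derivatives.

\section{Approximate Solutions}

For an admissible path, consider the metric $g_\Phi=g_Y+m_u$ on
$Y\times F$. If $\mu=(\mu_0,\dots,\mu_L)$ is a sequence of parallel TT
fields, write
$$\cK\mu=|du|^2\sum b_j(u)\mu_j.$$
Since $\dot m$ is TT, and $u$ is harmonic wherever $\dot m\ne0$,
\begin{equation}\label{adiab}
\Ric(g_\Phi)+g_\Phi=-\tfrac12\cK a-\tfrac14|\dot m|^2du^2
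-\tfrac12|du|^2\left(\ddot m-D_t\dot\Phi-\dot mm^{-1}\dot m\right).
\end{equation}
The last two terms are orthogonal to the TT tensors on each fiber.

Near $H_\pm$ the metric is a product. The collar of a short curve $c$,
of length $\ell\asymp\eps$, is $d\rho^2+\ell^2\cosh^2\!\rho\,d\theta^2$,
where $\theta\in\R/\mathbb Z$ and
$\iota(\rho,\theta)=(-\rho,-\theta)$. For each of the three tubes at the
corresponding end, choose a point $x$ in a disk of radius $c_3/n$ normal
to the core, where $c_3$ is a small constant. Let
$\gamma\subset Y\times\{\rho=0\}$ be the orbit of the screw field through
$x$. This gives $6k$ closed curves, which will be the fixed circles. Each
has length $\tau_\gamma\asymp\tau$ and, in a screw-invariant frame,
curvature vector
\begin{equation}\label{kappa}
\kappa=-\frac{P^2x}{1+P^2|x|^2}+O(|x|).
\end{equation}
We let $\tau_c$ be the sum of the three lengths $\tau_\gamma$ belonging
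to $c$. Let $r$ be the distance from these curves in $Y\times(-2,2)$,
smoothed where $r\gtrsim1/n$. For $r\le c_3/n$ we have Fermi coordinates
$(y,s)$, with $r=|y|$ and $y_3=\rho$, in which
$$g_Y+d\rho^2=dy^2+\Lambda^2ds^2+O(r^2),\qquad\Lambda=1-\kappa\cdot y.$$

Let $\psi(\rho)$ increase from 0 to 1 on $[-\frac12,\frac12]$, with
$\psi-\frac12$ odd. We give our circle bundle a connection form $\Theta$
which equals $d\theta+\psi\omega$ where $r\ge1$; since $\omega$ has
integer periods, this is trivial for $\rho\ge1$ as well as for
$\rho\le-1$. We require that the curvature $\Omega$ be
$\pm1/4\pi$ times the pull-back of the area form under $y/|y|$ when
$r\le c_3/2n$, and that
$$|\nabla^j\Omega|\lesssim r^{-j}(r^{-2}+n)\qquad(r\le1).$$
When $x=0$, take
$\Theta=d\theta\pm(\psi_1d\vartheta-P\psi_2\,ds)/2\pi$, where $\psi_1$
interpolates at unit scale between $\psi$ and $\frac12(1+\rho/r)$, and
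$\psi_2$ interpolates at scale $1/n$ between $\psi$ and $\frac12$. For
other $x$, move the core to $\gamma$ by a screw-equivariant
diffeomorphism, and correct the curvature by an exact form, both at
scale $1/n$. The involution extends by
$\theta\mapsto-\theta-\int\omega$, and we make all choices so that it
sends $\Theta$ to $-\Theta$. Put
$$g_\Omega=g_Y+d\rho^2+e^2,\qquad e=\ell\cosh\rho\;\Theta.$$

The missing circles are filled in by the Taub-NUT manifold $N$, which is
$\R^4$ with the hyper-K\"ahler metric \cite{gh}
$$g_N=V\,dy^2+V^{-1}\ell^2\Theta^2,\qquad V=1+\frac{\ell}{4\pi r}.$$
The functions $y_i$ are harmonic on $N$. Hence
\begin{equation}\label{inner}
\Ric(g_N+\Lambda^2ds^2)=\Lambda^{-1}\kappa\cdot\nabla^2_Ny .
\end{equation}
Choose cut-off functions $\chi_i$, equal to 1 for $r\le r_i/2$ and to 0
for $r\ge r_i$, where
$$r_0=n^{-1-\delta},\qquad r_1=n^{-3/2},\qquad r_2=n^{-1/4}.$$
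Our approximate solution $g$ on $M$ is
$\chi_0(g_N+\Lambda^2ds^2)+(1-\chi_0)g_\Omega$ in the modified regions,
and $g_\Phi$ elsewhere. It depends continuously on $\Phi$ and the points
$x$. From now on, all tensors are $\iota$-invariant.

Let $w\asymp\min(1,r+\eps)$, with $w=1$ away from the curves $\gamma$.
In going once around $\gamma$, the factor $N$ is turned about the
$y_3$-axis through an angle $O(n\tau)$. There is no further rotation of
the fibers: this is clear when $x=0$, and follows in general from
$\iota$-invariance and continuity. In co-rotating coordinates we
therefore have
\begin{equation}\label{model}
g=g_N+ds^2+O(nw)\qquad\text{on }\{r\le r_1\}\subset N\times S^1,
\end{equation}
with the corresponding bounds on derivatives. For $r\le1$, the volume of
$\{r\le t\}$ is $O(\eps\tau(t+\eps)^3)$. Applying the 3-dimensional
Hardy inequality on the slices transverse to $\gamma$ gives
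\begin{equation}\label{hardy}
\|\phi/w\|_{L^2}\lesssim\|\phi\|_{H^1}
\end{equation}
on $M$.

When pulled back by the exponential map, $g$ has bounded geometry at
scale $w$. Let $|h|_j$ be the function on $M$ which records the
scale-invariant $C^{j,1/2}$ norm of $h$ on a ball of this scale. Every
unit ball has volume $\gtrsim v^2$, where $v=(\eps\tau)^{1/2}$, and we
put
$$\|h\|_2=\sup w^\delta|h|_2+v^{-1}\big\||h|_2\big\|_{L^2},\qquad
\|f\|_0=\sup w^{2+\delta}|f|_0+v^{-1}\big\|w|f|_0\big\|_{L^2}.$$

Write $\Ric(g)+g=-\frac12\cK a+E$. By the Kaluza-Klein formulas
\cite[Ch.~9]{bes}, $\Ric(g_\Omega)+g_\Omega$ is the sum of a term
$O(\eps^2|\Omega|^2)$ and a constant multiple of the symmetric product
\begin{equation}\label{kk}
\ell\cosh^{-2}\!\rho\;d^*(\cosh^3\!\rho\;\Omega)\cdot e .
\end{equation}
Together with (\ref{inner}), this gives the following bounds in the
modified regions, where $|\rho|\le1$:
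$$|E|_0\lesssim\begin{cases}
n\eps w^{-2}+1,& r\le r_0/2,\\
\eps r^{-3}+\eps nr^{-1},& r_0/2\le r\le1,\\
\eps(1+|\omega|),& r\ge1.\end{cases}$$
On the slab $|u-j|\le1$, the $L^2$ norm of $|E|_0$ is $O(\eta_j/L)$, by
(\ref{slow}) and (\ref{adiab}). Since $\sum\eta_j^2\lesssim1/K$, we
conclude that
\begin{equation}\label{error}
\|E\|_0+\sup w^2|\Ric(g)+g|_0\lesssim n^{-1},\qquad
\|wE\|_{L^2}^2\lesssim\eps^3\log n.
\end{equation}

\section{The Linearized Equation}

Let $\cL=\nabla^*\nabla-2\mathring R$ be the Einstein operator on
symmetric 2-tensors. We first examine it on the bubble.

\begin{lem}\label{nut}
On $N\times\R$, the operator $\cL$ is $\cL_N-\partial_s^2$, where
$\cL_N\ge0$. Any solution of $\cL_Nh=0$ which is $O(r^{-\delta})$ at
infinity is a combination of the tensors $\nabla^2y_i$.
\end{lem}
\begin{proof}
On the trace and on the components involving $ds$, the operator $\cL_N$
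is the rough Laplacian, and the maximum principle applies. On the
remaining components it consists of three copies of the Hodge Laplacian
on anti-self-dual forms. It thus suffices to show that the decaying
harmonic anti-self-dual forms $\phi$ span at most a line; compare
\cite{hit}.

Since $N$ is Ricci-flat, the maximum principle gives $d\phi=0$. Decompose
$\phi$ under the circle action, with generator $X$. A component of
non-zero weight is a multiple of $d\,i_X\phi$. It decays exponentially,
because $\Delta|\phi|\ge c|\phi|$ near infinity, and so
$\int|\phi|^2=-\int\phi\wedge\bar\phi=0$. An invariant form is determined
by $i_X\phi=df$, and is closed exactly when $Vf$ is harmonic on
$\R^3-\{0\}$. As $Vf$ is $O(1/r)$ at the origin and $O(r^{1-\delta})$ at
infinity, $f$ is a combination of 1 and $1/V$.
\end{proof}

Since $\nabla^2y_3$ is odd under $\iota$, only the pair
$o=\ell\,(\nabla^2y_1,\nabla^2y_2)$ concerns us. It satisfies
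$|o|\lesssim\eps^2w^{-2}$. Given vectors $\lambda_\gamma\in\R^2$, let
$$\cO\lambda=\eps^{-2}\sum_\gamma\chi(r/\eps)\,\lambda_\gamma\cdot o,$$
where $\chi$ is a fixed cut-off function. The images of $\cK$ and $\cO$
will account for all the small eigenvalues of $\cL$ that we need to
remove.

\begin{lem}\label{coerce}
If $h$ vanishes where $r\le r_2/2$, and is orthogonal to the image of
$\cK$, then $\langle\cL h,h\rangle\gtrsim\|h\|^2_{H^1}$.
\end{lem}
\begin{proof}
Write $q(h)=\langle\cL h,h\rangle$. The curvature is bounded on the
support of $h$, so it is enough to bound $q(h)$ below by $\|h\|^2_{L^2}$,
up to errors $o(\|h\|^2_{H^1})$.

Consider first a product metric on $Y\times F$, for which $\cL$ preserves
the type of a tensor. On the two traces it is $\nabla^*\nabla+2$. On
mixed tensors it is $\nabla^*\nabla\ge1$, by Bochner's formula on $F$. On
horizontal traceless tensors it is $\nabla^*\nabla-1\ge\frac12$, by
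Koiso's formula \cite[\S12.H]{bes}. On vertical traceless tensors it is
$\nabla^*\nabla-2$. If $\Pi$ denotes fiberwise projection to the TT
tensors, the spectral gap noted before (\ref{slow}) thus gives
$$q(h)\gtrsim\|h-\Pi h\|^2+\|\nabla^Y\Pi h\|^2.$$
A bounded union of consecutive blocks satisfies a uniform Poincar\'e
inequality. This includes the end tubes, since their cross-sectional
area grows exponentially away from the core. The weights
$|du|^2b_j(u)$ are bounded and have integral 1, so
\begin{equation}\label{penalty}
q(h)+|\cK^*h|^2\gtrsim\|h\|^2.
\end{equation}

For $g_\Phi$, choose functions $\phi_i(u)$ with $\sum\phi_i^2=1$,
supported in slabs of width $D$ and having gradient $O(1/D)$. By
(\ref{slow}), on each slab the metric and the parallel fields are within
$O(D/K)$ of those of a product. Applying (\ref{penalty}) to each
$\phi_ih$ and summing produces errors $O(1/D+D/K)\|h\|^2_{H^1}$. Taking
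$D$ to be a large constant proves (\ref{penalty}) for $g_\Phi$.

Finally, the part of $(M,g)$ where $|\rho|\le2$ over a neighborhood of
$H_\pm$ is circle-invariant. There we write $h=h'+h''$, with $h'$ the
average, so that $\|h''\|\lesssim\eps\|\nabla h''\|$. Choose invariant
functions with $\phi_1^2+\phi_2^2=1$, where $\phi_1$ is supported in this
part and equals 1 on the modified region. Let $\tilde h$ be
$h'+\phi_2h''$ there, and $h$ elsewhere. Then
$$q(h)=q(\tilde h)+q(\phi_1h'')+O(\|h''\|^2),\qquad
q(\phi_1h'')\ge\tfrac12\|\nabla(\phi_1h'')\|^2.$$
Since $\tilde h$ is invariant on the modified region, replacing $\Theta$
by $d\theta$ turns it into a tensor on $Y\times F$. This changes $q$ by
$o(\|h\|^2_{H^1})$, because $\eps(|\Omega|+|\nabla\Omega|)\to0$ where
$r\ge r_2/2$. The previous case now applies.
\end{proof}

\begin{prop}\label{linear}
For each $f$ there is a unique solution $(h,\mu,\lambda)$ of
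$$\cL h=f+\cK\mu+\cO\lambda$$
with $h$ orthogonal to the images of $\cK$ and $\cO$. It satisfies
\begin{gather}
\|h\|_2\lesssim n^{2\delta}\|f\|_0,\label{sup}\\
\|(1-\chi_2)h\|_{H^1}\lesssim\|wf\|_{L^2}+r_2^{1/2-\delta}v\|h\|_2.
\label{energy}
\end{gather}
\end{prop}
\begin{proof}
The problem has index zero, so only the estimates need proof. Pairing
the equation with $(1-\chi_2)^2h$, and using Lemma \ref{coerce} and
(\ref{hardy}), gives (\ref{energy}). Pairing it with $\cK\mu$ then shows
that $(\sum|\mu_j|^2)^{1/2}$ obeys the same bound. Next, (\ref{model})
and $\cL_No=0$ give
\begin{equation}\label{test}
|\langle h,\cL(\chi_1o)\rangle|\lesssim
\eps^{2-\delta}\tau\,(n\eps+\eps/r_1)\|h\|_2,
\end{equation}
while $|\langle f,\chi_1o\rangle|\lesssim\eps^{2-\delta}\tau\|f\|_0$ and
$|\langle\cO\lambda,\chi_1o\rangle|\asymp\eps^2\tau|\lambda_\gamma|$.
Hence
$$\|\cO\lambda\|_0\lesssim\eps^\delta|\lambda|
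\lesssim\|f\|_0+o(\|h\|_2).$$

If (\ref{sup}) fails, there is a sequence with $\|h\|_2=1$ and
$n^{2\delta}\|f\|_0\to0$. By (\ref{energy}) and local Schauder estimates,
both parts of the norm of $h$ tend to zero on $\{w\ge w_0\}$, for every
fixed $w_0>0$. The rest of $M$ contributes $O(w_0^{3/2-\delta})$ to the
$L^2$ part. By Schauder estimates once more, there must be points at
which $w=w_n\to0$ and $w^\delta|h|\gtrsim1$. Rescale distances by $1/w_n$,
and $h$ by $w_n^\delta$, and pass to a subsequence.

If $w_n/\eps\to\infty$, the circle fibers collapse. After unwrapping the
$s$-direction, we obtain a non-zero tensor with harmonic components on
the complement of a line or a helix in flat $\R^4$. It is bounded by a
multiple of the distance to this curve raised to the power $-\delta$.
Such a singularity is removable, and the mean value property and
Liouville's theorem show that the tensor vanishes.

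Otherwise $w_n\asymp\eps$. Use the product structure (\ref{model}), and
let $h^\perp$ be the difference between $h$ and its average over $S^1$.
Since $\cO\lambda$ is independent of $s$, on $\{r\le r_1\}$ we have
$$|(\cL_N-\partial_s^2)h^\perp|\lesssim(\|f\|_0+nr_1)\,w^{-2-\delta}.$$
This operator is at least $(2\pi/\tau_\gamma)^2$ on tensors of average
zero. Pair with $\chi_1^2e^{-2r/\tau_\gamma}h^\perp$. The cut-off error
is exponentially small in $r_1/\tau=n^{1/2}$, and we find that the root
mean square of $\eps^\delta h^\perp$ on each region $r\le C\eps$ is
$$O\big((\tau/\eps)^2(\|f\|_0+n^{-1/2})\big)=o(1).$$
The limit is therefore independent of $s$. It is a non-zero
$\iota$-invariant solution as in Lemma \ref{nut}, and is orthogonal to
$\chi o$. This is again a contradiction.
\end{proof}

\section{The Balancing Condition}

Let $B_g=-\operatorname{div}_g+\frac12d\operatorname{tr}_g$ be the
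Bianchi operator, and consider
$$\mathcal E(h)=\Ric(g+h)+g+h+\operatorname{sym}\nabla^{g+h}(B_gh).$$
Its expansion is
\begin{equation}\label{expand}
\mathcal E(h)=-\tfrac12\cK a+E+\tfrac12\cL h+(\Ric(g)+g)*h+Q(h),
\end{equation}
where $Q(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and
$\mathrm{Rm}*h*h$, with coefficients depending smoothly on $h$. On a ball
of radius $t\ll\eps^\delta$ for the norm $\|\cdot\|_2$, the last two
terms have Lipschitz constant $O(n^{-1}+\eps^{-\delta}t)$. By
(\ref{error}), Proposition \ref{linear} and the contraction principle, we
can therefore solve
\begin{equation}\label{solved}
\mathcal E(h)=\cK\mu+\cO\lambda,
\end{equation}
with $h$ orthogonal to the images of $\cK$ and $\cO$. The solution
depends continuously on $\Phi$ and the points $x$, and
\begin{equation}\label{size}
\|h\|_2\lesssim n^{-1+2\delta},\qquad |h|\lesssim n^{-1+5\delta},\qquad
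\int_M|\nabla h|^2+w^{-2}|h|^2\lesssim\eps^3\log n.
\end{equation}
For the last bound, use (\ref{energy}) and (\ref{hardy}) where
$r\ge r_2$, and the first bound where $r\le r_2$, noting that
$r_2^{1/2-\delta}vn^{-1+2\delta}=o(\eps^{3/2})$.

It remains to choose the parameters so that $\mu$ and $\lambda$ vanish.

\begin{prop}\label{force}
We have $\lambda_\gamma=c_\gamma\eps\,(\kappa+o(n))$ with positive
numbers $c_\gamma\asymp1$, and
$$\textstyle\sum_j|(2G\mu+Ga-p)_j|=o(1/L).$$
\end{prop}
\begin{proof}
Pair (\ref{solved}) with $\chi_1o$, and divide by $\eps^2\tau$. By
(\ref{inner}) and rotational symmetry, $E$ contributes a positive
multiple of $\eps(\kappa+o(n))$. The term $\cL h$ contributes
$O(n^{-3/2+5\delta})$, by (\ref{test}), and the last two terms of
(\ref{expand}) contribute $O(n^{-2+10\delta})$. Both errors are
$o(\eps n)$, which proves the first assertion.

For the second, take any parallel TT fields $\nu_j$ of norm at most 1,
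and put $Z=\sum z_j(u)\nu_j$. Near $H_-$ this is the fixed tensor
$\nu_0$. Expanding a holomorphic quadratic differential in Fourier series
on the collar shows that, for $|\rho|\le2$,
$$\nu_0=\frac{A\,(d\rho^2-e^2)+2A'\,d\rho\,e}{\cosh^2\rho},\qquad
|A|+|A'|\lesssim\eps^{-1/2},\qquad d\ell(\nu_0)=-\tfrac12A\ell,$$
up to an error which is exponentially small in $1/\eps$. We cut off this
error, use the formula to define $Z$ on the modified region, and multiply
by $1-\chi_1$. We do the same at the other end. Then
$|Z|+w|\nabla Z|\lesssim\eps^{-1/2}$ on $M$, and
$$\langle\cK\mu,Z\rangle=\sum\langle(G\mu)_j,\nu_j\rangle,\qquad
\langle\cO\lambda,Z\rangle=0.$$
We pair $Z$ with the remaining terms of (\ref{expand}) in turn. By
(\ref{scales}) and the choice of $\eps$,
\begin{equation}\label{room}
\eps^{5/2}\log n=o(1/L),\qquad K^{-1/2}(\eps^3\log n)^{1/2}=o(1/L).
\end{equation}

\emph{The terms involving $h$.} After one integration by parts,
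(\ref{size}) and (\ref{room}) show that $\langle Q(h),Z\rangle=o(1/L)$.
On the slab $|u-j|\le1$, the estimates (\ref{slow}) give
$$\cL Z=-|du|^2\sum z_i''(u)\nu_i+O_{L^2}(\eta_j),\qquad
(\Ric(g)+g)*Z=O_{L^2}(\eta_j).$$
The displayed sum lies in the image of $\cK$, and so is orthogonal to
$h$. The errors contribute $O(K^{-1/2}\|h\|_{L^2})=o(1/L)$. Near the
ends, where $r\ge r_2$, both $\cL Z$ and $(\Ric(g)+g)*Z$ have $L^2$ norm
$O(\eps\sqrt{\log n})$, and (\ref{room}) applies again. Where
$r\le r_2$, they are $O(\eps^{1/2}(r^{-3}+nr^{-1}))$, apart from a term
$O(\eps^{-1/2}r_1^{-2})$ on the support of $d\chi_1$. Their $L^1$ norms
there are consequently
$$O\big(\eps^{3/2}\tau\,(\log n+nr_2^2+r_1/\eps)\big)
=O(n^{1/2+\delta}/L),$$
and the pointwise bound in (\ref{size}) suffices.

\emph{The term $E$.} By (\ref{adiab}), only the modified regions
contribute. On the support of $Z$, write $g=g_\Omega+T$, where $T$ is
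supported in $r\le r_0$ and
$$T=\chi_0\frac{\ell}{4\pi r}(dy^2-e^2)+O(\eps^2r^{-2}+r^2).$$
The terms quadratic in $\Omega$ contribute $O(\eps^{5/2}\log n)$. The
linear term (\ref{kk}) pairs only with the $A'$ part of $Z$. Computed
with $g_\Omega$, the integrand is a function of $\rho$ times
$(1-\chi_1)\operatorname{div}_Y\Omega(\cdot,\partial_\rho)$. Its integral
over $Y$ vanishes, because $\Omega(\nabla r,\cdot)=0$ on the support of
$d\chi_1$.

The effect of $T$ may be computed from its leading term, using the
linearized Ricci tensor of the flat metric $dy^2+ds^2+e^2$. The total
error in doing so, and in using $g_\Omega$ for the pairing above, is
$$\lesssim\eps^{-1/2}\,\eps\tau\int_{r_1/2}^{r_0}
\left(\frac{n\eps}{r^2}+\frac{\eps^2}{r^4}+1\right)r^2\,dr=o(1/L).$$
The tensor $r^{-1}(dy^2-e^2)$ is harmonic, and is annihilated by the flat
Bianchi operator. The gauge part of the linearized Ricci tensor is thus
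the symmetrized derivative of a 1-form supported in
$r_0/2\le r\le r_0$, and integrates to zero against the constant tensor
$Z$. What remains is
$$-\frac12\cdot2A\cdot\ell\tau_\gamma\int_{r\ge r_0/2}
\Delta\Big(\frac{\chi_0\ell}{4\pi r}\Big)\,d^3y
=-A\ell^2\tau_\gamma=\tau_\gamma\,d(\ell^2)(\nu_0).$$
Summing over all the curves $\gamma$ gives
$$\langle E,Z\rangle=\tfrac12\sum\langle p_j,\nu_j\rangle+o(1/L).$$
Since the $\nu_j$ were arbitrary, the proposition follows.
\end{proof}

We can now prove Theorem \ref{main}. Consider the section
$(-2G\mu,\lambda)$ on the product of the set of admissible paths with the
$6k$ disks of positions $x$. By (\ref{kappa}), the vector $\kappa$ has
length $\asymp n$ and winding number 1 on the boundary of each disk.
Propositions \ref{degree} and \ref{force} show that our section is
homotopic to $(Ga-p,\kappa)$ without zeros on the boundary. We may further
deform the coefficients $\tau_c$ to their values at $x=0$, and so obtain
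a product of sections of odd degree. There are therefore parameters for
which $\mu=0$ and $\lambda=0$.

For these parameters, put $g'=g+h$ and $X=B_gh$. Applying $B_{g'}$ to
$\mathcal E(h)=0$ gives
$$\nabla^*\nabla X-\Ric(g')X=0.$$
But $\Ric(g')=-g'+o(w^{-2})$, so integration and (\ref{hardy}) imply that
$X=0$. Thus $\Ric(g')=-g'$. The curvature of $g'$ has size $\eps^{-2}$ on
the fixed circles and is bounded away from them, so $g'$ is not locally
symmetric. Its volume is $(1+o(1))\,2\pi|\chi(F)|\vol Y$, and
$\vol Y\asymp L\to\infty$. Proposition \ref{top} supplies the map $f$,
and Theorem \ref{main} follows.

\end{document}
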